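\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\newcommand{\defn}[1]{\textit{\textbf{\boldmath #1}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Wide Bridges and Subpolynomial Greedy Routing on Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Kleinberg's model of social search, each node of a base graph receives one extra long-range tie, and a message always moves to the contact that is closest to its target. On a grid, suitable ties make this greedy rule polylogarithmically fast. On an arbitrary base graph with $n$ nodes, the best known choice of ties gives $\tilde O(n^{1/3})$ steps, while the best lower bound is $2^{\Omega(\sqrt{\log n})}$. It has been open since 2007 whether some graphs force greedy routing to take polynomial time.

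We show that no graph does. Every connected graph admits one tie per node with which greedy routing joins every pair of nodes in $\exp(O((\log n)^{2/3}(\log\log n)^{1/3}))=n^{o(1)}$ steps. The construction has a parallel in the theory of complex contagions. Long ties are bundled into wide bridges, each bridge lands where another one begins, and the bridges are stacked recursively over a sequence of volumes.
\end{abstract}

\section{Introduction}

People can pass a letter to a distant stranger through a short chain of acquaintances, although none of them sees the whole network~\cite{Milgram}. Kleinberg~\cite{Kleinberg} explained this with a model that has two kinds of edges. The \emph{strong ties} form a base graph whose distances everybody knows. Each node also has one \emph{weak tie}, known only to itself. In \emph{greedy routing}, the holder of a message forwards it to the contact nearest to the target, where distance is measured in the base graph. If the base graph is a grid and the weak ties have the right spatial distribution, then the message arrives after $O(\log^2 n)$ steps in expectation.

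Real social structure is not a grid, and this raises a basic question~\cite{DHLS,KleinbergICM}: how well can an \emph{arbitrary} graph be prepared for greedy routing? An \emph{augmentation scheme} gives each node a probability distribution, from which the node independently draws its weak tie. The \emph{greedy diameter} of the scheme is the expected number of routing steps for the worst source and target. We want a scheme of small greedy diameter for every connected graph on $n$ nodes.

\paragraph{Prior Work}
Uniformly random ties give greedy diameter $O(\sqrt n)$ on every graph. In 2007, Fraigniaud, Gavoille, Kosowski, Lebhar and Lotker~\cite{FGKLL} improved this to $\tilde O(n^{1/3})$ by drawing each tie from a ball of random radius. To our knowledge this is still the best general bound. In the other direction, Fraigniaud, Lebhar and Lotker~\cite{FLL} found graphs on which every scheme has greedy diameter $2^{\Omega(\sqrt{\log n})}$.

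Fraigniaud and Giakkoupis~\cite{FG} came close to this lower bound, with $2^{(\log n)^{1/2+o(1)}}$ steps, by changing the routing rule. Their algorithm declines a long tie unless the tie makes enough progress. For the greedy rule itself, it was not known whether the truth is polynomial or subpolynomial in $n$.

\subsection{Our Results}

We prove that it is subpolynomial. For every connected graph there is a choice of one weak tie per node under which every greedy route has at most
\[
\exp\Big(O\big((\log n)^{2/3}(\log\log n)^{1/3}\big)\Big)
\]
steps (Theorem~\ref{thm:main}). The ties are fixed, so they form an augmentation scheme, and the bound holds in the worst case as well as in expectation. Together with~\cite{FLL}, this shows that the optimal greedy diameter of the worst $n$-node graph is superpolylogarithmic but $n^{o(1)}$.

We do not determine its exact order: the exponent of $\log n$ in its logarithm lies between $1/2$ and $2/3$. Our constants are large, and our ties are engineered rather than drawn from a natural spatial law.

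The difficulty is that greedy routing cannot decline a tie. A very long tie that gains almost nothing throws the message sideways, and this can undo the work that shorter ties were doing locally. Long ties should therefore be rare. But a long tie may be useful only once in $K$ tries. If rare ties are scattered independently, then each of the roughly $\log_K n$ volume scales can cost a factor $K$, and nothing is saved.

The way out has a parallel in the analysis of complex contagions by Ebrahimi, Gao, Ghasemiesfeh and Schoenebeck~\cite{EGGS}. There an isolated weak tie achieves little. What matters is a \emph{wide bridge}~\cite{CM}, a bundle of ties between the same two places. Such a bridge creates a new seed at its far end, the seed restarts the process, and a recursion over volumes bounds the total time. We build a similar mechanism on purpose. A bridge is a patch of nodes whose ties all lead into one region, and each of these ties lands at the center of another such patch. A message that meets a bridge gets more than $K$ tries in quick succession and is then left alone for a long time. As a result, the factor $K$ is not paid again at every scale.

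A bridge carries the message to the best $1/K$ fraction of its region. This may be little progress. We choose the boundaries of the regions so that, in that case, the territory ahead of the message is sparse. The ties of the previous scale then make the message accelerate geometrically. With $k$ scales, each scale multiplies the manageable volume by $K$ and the time by only $(\log n)^{O(k)}$, which gives the bound.

\paragraph{Organization of This Paper}
Section~\ref{sec:prelim} fixes the model and the parameters. Section~\ref{sec:upper} states the theorem and reduces it to one recursive step. Section~\ref{sec:bridges} builds and analyzes the bridges. Section~\ref{sec:related} discusses related work, and the appendix proves two routine lemmas.

\section{Preliminaries}\label{sec:prelim}

Let $G$ be a connected, undirected, unweighted graph on $n$ nodes, and let $L=\lceil\log_2 n\rceil$. We assume throughout that $n$ exceeds a large absolute constant. All distances $d(u,v)$, closed balls $B(u,r)$ and diameters refer to $G$. For a set $S$ of nodes, put
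\[
S_h=\{v: B(v,h)\subseteq S\}.
\]
Any node within distance $a\le h$ of $S_h$ belongs to $S_{h-a}$.

Given a target $t$, the \defn{level} of $v$ is $f(v)=d(v,t)$. For each $t$, fix any total order of the nodes that refines the order by level. It serves only to decide between equal distances.

\begin{definition}
A \defn{network} is $G$ together with at most one directed \defn{tie} out of each node. The \defn{route} to $t$ moves from a node $u\ne t$ to the lowest node among the neighbors of $u$ in $G$ and the end of the tie of $u$. The step is \defn{local} if it goes to a neighbor in $G$, and is a \defn{jump} otherwise. The \defn{gain} of a part of a route is its decrease in level.
\end{definition}

Every step gains at least $1$. A local step gains exactly $1$, and its destination is the same in all networks. A node without a tie can be given a tie to one of its neighbors, which changes no route.

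We use the sparse covers of Awerbuch and Peleg~\cite{AP}. A proof is included in Appendix~\ref{app}.

\begin{lemma}\label{lem:cover}
For every integer $\rho\ge1$ there is a family of sets, called the $\rho$-cover, such that every ball of radius $\rho$ lies in some set, every set has diameter at most $4L\rho$, and every node lies in at most $2L$ sets.
\end{lemma}

\paragraph{Parameters}
There are $k$ stages, and the volume grows by a factor $K$ in each. For $0\le j\le k$ let
\begin{gather*}
k=\lceil (L/\log_2L)^{1/3}\rceil,\qquad \beta=L^{15},\qquad K=\beta^{2k^2},\\
\ell=L^2K,\qquad b=8L\ell,\qquad I=L^2\ell,\qquad m_j=L^8K^{j+2},\qquad R=\beta^{k+2}Im_0,\\
\eps_j=\beta^{j-k-1},\qquad \gamma_j=\beta^{-j-k-2},\qquad \Lambda_j=\eps_j/\gamma_j=\beta^{2j+1}.
\end{gather*}
The time scales are
\[
T_0=Im_0,\qquad \tau_1=K^3,\qquad \tau_j=4LT_{j-1}/\gamma_{j-1}\quad(j\ge2),\qquad T_j=L^{13}\tau_j\quad(j\ge1).
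\]
The following computations are also in Appendix~\ref{app}.

\begin{lemma}\label{lem:par}
For $1\le j\le k$:
\begin{enumerate}
\item[(a)] $T_j\le K^4$, $m_k>n$, $R\le n$ and $\gamma_kn\ge1$;
\item[(b)] $m_{j-1}\ge L^{10}\tau_j/\ell$;
\item[(c)] $I\le\gamma_jR\le\tau_j$ and $\eps_{j-1}R\ge\beta Im_0$;
\item[(d)] $4I(2\ell+1)\le\tau_j/4$ and $Im_0=L^{12}\tau_1$.
\end{enumerate}
\end{lemma}

\paragraph{Pads and Gates}
A message will enter a bridge at a pad and land at a gate. The \defn{pads} are the nonempty sets $S_\ell$, where $S$ belongs to the $2\ell$-cover. Each pad has diameter at most $b$. Each node $v$ has a \defn{home pad}, fixed once and for all, that contains $B(v,\ell)$. A ball $B(v,\ell)$ meets at most $2L$ pads, because it can meet $S_\ell$ only if $v\in S$.

The \defn{gates} form a maximal set of nodes with pairwise distances greater than $3I$. Thus every node is within $3I$ of a gate. The \defn{core} of a gate $z$ is $B(z,I)$, and its \defn{zone} is $B(z,I+\ell)$. A ball of radius $\ell$ meets at most one zone.

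We measure volume by counting gates. Put $r_0(u)=R$. For $j\ge1$, let $r_j(u)$ be the least integer $r\ge R$ such that $B(u,r)$ contains at least $m_j$ gates, and let $r_j(u)=n^2$ if there is no such integer. The functions $r_j$ are $1$-Lipschitz and nondecreasing in $j$. For $j\ge1$, if $r_j(u)>R$ then $B(u,r_j(u)-1)$ contains fewer than $m_j$ gates.

\section{The Upper Bound}\label{sec:upper}

\begin{theorem}\label{thm:main}
For every connected graph $G$ on $n$ nodes there is a network in which every greedy route has at most $\exp(O((\log n)^{2/3}(\log\log n)^{1/3}))$ steps.
\end{theorem}

The induction has to control how far a route wanders as well as how fast it gains.

\begin{definition}
The \defn{$j$-leg} from $u$ is the initial part of the route from $u$, up to the first time that it has gained at least $\gamma_jr_j(u)$ or has reached $t$. A network is \defn{$j$-navigable} if the following hold.
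\begin{enumerate}
\item[(N1)] Every tie has a rank in $\{1,\dots,j\}$. A tie of rank $i$ ends at a gate, and all ties that start in the core of this gate have rank greater than $i$.
\item[(N2)] For all $u$ and $t$, the $j$-leg from $u$ has at most $T_j$ steps and stays in $B(u,\eps_jr_j(u))$.
\end{enumerate}
\end{definition}

By (N1), the jumps among any $I$ consecutive steps have strictly increasing ranks. Hence
\begin{equation}\label{eq:jumps}
\text{any $I$ consecutive steps of a route include at most $k$ jumps.}
\end{equation}

\begin{lemma}\label{lem:step}
Let $1\le j\le k$. If $G$ has a $(j-1)$-navigable network, then it has a $j$-navigable network.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The network without ties is $0$-navigable, since its legs consist of at most $\gamma_0R=T_0$ local steps. By Lemma~\ref{lem:step} there is a $k$-navigable network. By Lemma~\ref{lem:par}(a), $r_k$ equals $n^2$ everywhere and $\gamma_kn^2\ge n$. So a $k$-leg can only end at $t$. Every route therefore has at most $T_k\le K^4$ steps, and $\log K=O(k^2\log L)=O(L^{2/3}(\log L)^{1/3})$.
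\end{proof}

The rest of the paper proves Lemma~\ref{lem:step}. Fix $j$ and a $(j-1)$-navigable network. We call this network, its routes and its $(j-1)$-legs \defn{old}. We write $m,r,\eps,\gamma,\Lambda,T$ for the quantities with index $j-1$. We write $r^+,\eps^+,\gamma^+,T^+$ for those with index $j$, and $\tau=\tau_j$.

An old route splits into consecutive old legs. If $w\ne t$ is the end of one of these legs on the old route from $v$, then summing (N2) over the legs gives
\begin{equation}\label{eq:straight}
d(v,w)\le\Lambda\,\big(f(v)-f(w)\big).
\end{equation}

\subsection{Choosing the Regions}

We first choose the regions that the bridges will serve. Property (R3) says that it is enough to get near a suitable region, at the level of its best gates.

\begin{lemma}\label{lem:regions}
There is a family of nonempty sets, called \defn{regions}, with the following properties.
\begin{enumerate}
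\item[(R1)] Every node lies in at most $L^5$ regions.
\item[(R2)] Every region $W$ contains fewer than $Km$ gates, and has diameter at most $\eps r^+(v)$ for each $v\in W$.
\item[(R3)] For every target $t$ and every node $y$ with $r^+(y)>R$, there is a region $W=W(t,y)\supseteq B(y,b)$ for which the following holds. Let $\theta$ be the minimum of $f(y)$ and the $m$-th smallest level of a gate in $W$, where the latter is $\infty$ if $W$ has fewer than $m$ gates. Let
\[
f^*=\max\Big(f(y)-\frac{\gamma\, r^+(y)}{2^{11}L},\ 0\Big),
\]
and let $v$ satisfy $f(v)\le\theta$ and $d(v,W)\le3I$. If $j=1$, then $f(v)\le f^*+10Im$. If $j\ge2$, then the old route from $v$ reaches level at most $f^*$ within $3\tau/4$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $y$ with $r^+(y)>R$, let $\rho$ be the power of two with
\[
\frac{\eps r^+(y)}{64L}<\rho\le\frac{\eps r^+(y)}{32L}.
\]
Lemma~\ref{lem:par}(c) gives $\rho\ge10Im_0$. Choose a set $S\supseteq B(y,4\rho)$ in the $4\rho$-cover. Its diameter is at most $16L\rho\le\eps r^+(y)/2$. So $S$ contains fewer than $m_j=Km$ gates, and $r^+\ge r^+(y)/2$ on $S$.

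For each pair $(\rho,S)$ that arises, we select $L^2$ integers $h\in(\rho,2\rho]$ and declare the sets $S_h$ to be regions. Then (R2) holds, and $S_h\supseteq B(y,2\rho)\supseteq B(y,b)$. There are at most $2L+1$ values of $\rho$, so (R1) holds too. It remains to select the depths $h$.

Fix $t$ and $y$. For integers $0\le h\le2\rho$, let $\theta(h)$ be the value of $\theta$ for the set $S_h$. This function is nondecreasing. Put $g=\rho/(32\Lambda)$, and note that $g>\gamma r^+(y)/(2^{11}L)$. Call $h\in(\rho,2\rho]$ \emph{steep} if $\theta(h)\le f(y)-g$, and \emph{flat} if
\[
\theta(h-a)>\theta(h)-\frac{a}{4\Lambda}\qquad\text{for all integers }1\le a\le\rho/2 .
\]

We claim that at least $\rho/8$ depths are steep or flat. The argument is that of the rising sun lemma~\cite{Riesz}. If $5\rho/4$ is steep, then so is every depth in $(\rho,5\rho/4]$. Otherwise $\theta$ increases by less than $g$ on $[5\rho/4,2\rho]$. Take the largest depth $h\in(7\rho/4,2\rho]$ that is not flat, with an $a$ that witnesses this. Then take the largest such depth that is at most $h-a$, and continue in this way. The intervals $(h-a,h]$ are disjoint, lie in $(5\rho/4,2\rho]$, and cover all depths in $(7\rho/4,2\rho]$ that are not flat. Their total length is at most $4\Lambda g=\rho/8$. This proves the claim.

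Select the depths independently and uniformly. Since $n^2(7/8)^{L^2}<1$, some selection offers a steep or flat depth $h$ to every pair $(t,y)$. Fix such a selection, let $W(t,y)=S_h$, and let $v$ be as in (R3).

\emph{The case $j=1$.} If $f(y)\le7Im$, there is nothing to prove. Otherwise follow a shortest path from $y$ to $t$ for $\min(\rho,f(y))\ge7Im$ edges. On its last $7Im$ edges take $m$ nodes spaced $7I$ apart. Their nearest gates are distinct and lie in $B(y,2\rho)\subseteq W$. These gates have level at most $\max(f(y)-\rho,0)+10Im$. As $\rho\ge g$, we get $f(v)\le\theta(h)\le f^*+10Im$.

\emph{The case $j\ge2$.} If $h$ is steep, then $f(v)\le f^*$ already. Suppose that $h$ is flat. Let $w_1,w_2,\dots$ be the ends of the old legs on the route from $v$, and put $g_i=f(v)-f(w_i)$. Consider any $i\ge1$ with $w_i\ne t$ and $g_i<g$. We have $g_i\ge\gamma R\ge I$, and we claim that $r(w_i)>g_i/2$.

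If not, then $B(w_i,g_i/2)$ contains $m$ gates. Their levels are at most $f(v)-g_i/2\le\theta(h)-g_i/2$. By~\eqref{eq:straight}, their distance from $W$ is at most
\[
3I+\Lambda g_i+g_i/2\ \le\ a:=2\Lambda g_i\ \le\ \rho/2 .
\]
So they lie in $S_{h-a}$, and $\theta(h-a)\le\theta(h)-a/(4\Lambda)$. This contradicts flatness.

Consequently the next leg either reaches $t$ or gives $g_{i+1}\ge(1+\gamma/2)g_i$. Since $(1+\gamma/2)^{2L/\gamma}\ge n$, the route reaches $t$ or gains $g$ within $3L/\gamma$ legs. This takes at most $3LT/\gamma=3\tau/4$ steps. As $f(v)\le f(y)$, the level is then at most $f^*$.
\end{proof}

\section{Wide Bridges}\label{sec:bridges}

We describe the new network, state three lemmas about its routes, and deduce Lemma~\ref{lem:step}. The proofs of the three lemmas come afterwards.

\paragraph{The Construction}
Let $q=\ell/(L^8\tau)$ and $p=L^2/m$. Lemma~\ref{lem:par}(b) gives $p\le q$. For every region $W$ we place the following marks, all independently.
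\begin{itemize}
\item For each pad $Q\subseteq W$, the \defn{entry mark} $(Q,W)$ is present with probability $q$. It \defn{touches} the nodes of $Q$.
\item For each gate $z\in W$, the \defn{relay mark} $(z,W)$ is present with probability $p$. It touches the zone of $z$, and makes $z$ a \defn{relay} of $W$.
\end{itemize}
Nodes touched by no present mark keep their old ties. Nodes in the core of a relay lose their ties. Every other touched node $v$ picks, by a fixed rule, one present mark that touches it. Say this mark belongs to $W$. Then $v$ orders the gates of $W$ uniformly at random, independently of everything else, and replaces its tie by a \defn{$W$-tie} to the first relay of $W$ in this order. If $W$ has no relay, then $v$ is left without a tie.

The new ties get rank $j$. The new network then satisfies (N1), and hence~\eqref{eq:jumps}, for every outcome.

\paragraph{Revealing the Marks}
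Fix $u$ and $t$. Let $x_0=u,x_1,\dots$ be the new route, which stays at $t$ after it arrives. We reveal the randomness along this route. At each time $s$ with $x_s\ne t$, we first \defn{probe} all marks that would touch $x_s$ if present. If $x_s$ is due to receive a $W$-tie, we then \defn{scan} its ordering, and reveal the marks $(z,W)$ one at a time up to the first relay. A mark is \defn{found} when it is first revealed to be present. A mark found by a probe is a \defn{surprise}. We record three facts.

\begin{enumerate}
\item[(F1)] \emph{Given the past, the number of surprises in the next $s\ge\ell$ steps is dominated by a binomial variable of mean at most $2s/(L\tau)$.}

By~\eqref{eq:jumps}, the nodes of $\ell$ consecutive steps lie in $k+1$ balls of radius $\ell$. By (R1), they cause at most $(k+1)(2L+1)L^5\le L^7$ distinct marks to be probed. So $s$ steps probe at most $2L^7s/\ell$ marks. The unrevealed marks are independent, and each is present with probability at most $q$.

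\item[(F2)] \emph{The first mark of a region to be found is a surprise.}

A scan for $W$ happens only at a node touched by a present mark of $W$, and this mark has been probed.

\item[(F3)] \emph{A mark found at time $s$ touches no node other than $t$ of level at most $f(x_{s+4I})$.}

If the mark is found by a probe, it touches $x_s$ and only nodes within $3I$ of $x_s$. If it is found by a scan, its gate is the end of the tie of $x_s$, and so has level at least $f(x_{s+1})$. In both cases it touches only levels at least $f(x_{s+1})-3I$.
\end{enumerate}

\paragraph{Trials}
Suppose that $r^+(u)\ge2R$. Call a time \defn{calm} if no mark was found during the previous $4I$ steps. A \defn{trial} is a period of $2\tau$ steps. The first trial starts at time $0$, and each later one starts at the first calm time at which the previous one is over. By (F3), marks found before a trial touch none of the nodes from which the route moves during the trial. So, until its first surprise, a trial follows the old route from its starting node.

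Consider the first $\tau$ steps of this old route. The trial is \defn{degenerate} if they reach $t$ or a node where $r^+\le r^+(u)/2$. A degenerate trial \defn{succeeds} if it has no surprise.

Otherwise, cut these steps into $\lfloor\tau/I\rfloor$ blocks of $I$ steps, ignoring the remainder. By~\eqref{eq:jumps}, block $i$ contains a run of $b+1$ consecutive local steps, because $(I-k)/(k+1)\ge b+1$. Let $y_i$ be the last node of the first such run, let $Q_i$ be its home pad, and let $W_i=W(t,y_i)$. This region is defined since $r^+(y_i)>R$, and it contains $Q_i$. We call the entry marks $(Q_i,W_i)$ the \defn{candidates}. The trial \defn{succeeds} if it has exactly one surprise and this surprise is a candidate.

All of $Q_i$ has level at most $f(y_i)+b$, so $Q_i$ lies strictly below the first node of its run. Entry marks are revealed only by probes. Hence the candidates are distinct, and they are all unrevealed when the trial starts.

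\medskip
We will work on the following events.
\begin{enumerate}
\item[(E1)] Every region has at most $2\ell$ relays. Every region with at least $m$ gates has a relay.
\item[(E2)] For every region $W$ with at least $m$ gates, any $\ell$ successive $W$-ties at nodes of the route include one that ends at one of the $m$ lowest gates of $W$.
\item[(E3)] There are at most $L^{13}$ surprises in the first $T^+$ steps.
\item[(E4)] If $r^+(u)\ge2R$, then one of the first $L^{12}$ trials succeeds.
\end{enumerate}

\begin{lemma}\label{lem:likely}
With probability $1-o(n^{-2})$, all of (E1)--(E4) hold.
\end{lemma}

\begin{lemma}\label{lem:drift}
On (E3), the route stays in $B(u,\eps^+r^+(u))$ up to and including the earlier of time $T^+$ and the end of its $j$-leg.
\end{lemma}

\begin{lemma}\label{lem:cross}
Assume (E1) and (E2). Suppose that a nondegenerate trial succeeds with candidate $(Q_i,W_i)$, and does not reach $t$. Then within its first $5\tau/4$ steps it reaches a node $v$ as in (R3) for $y=y_i$. From $v$ it follows the old route until the trial ends.
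\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By Lemma~\ref{lem:likely} and a union bound, some outcome satisfies (E1)--(E4) for all pairs $(u,t)$. We check (N2) for this outcome. By Lemma~\ref{lem:drift}, it suffices to show that the $j$-leg from $u$ ends by time $T^+$.

If $r^+(u)<2R$, then the leg has at most $2\tau$ steps by Lemma~\ref{lem:par}(c). So let $r^+(u)\ge2R$. By (F2), (E1) and (E3), at most $L^{13}(2\ell+1)$ marks are found in the first $T^+$ steps. By Lemma~\ref{lem:par}(d), at most
\[
4I\cdot L^{13}(2\ell+1)\le T^+/4
\]
of these times are not calm. The first $L^{12}$ trials are therefore over by time $2L^{12}\tau+T^+/4\le T^+/2$. One of them succeeds, and we may assume that it does not reach $t$.

If this trial is degenerate, then the route visits a node at distance at least $r^+(u)/2$ from $u$. Since $\eps^+<1/2$, Lemma~\ref{lem:drift} shows that the leg has already ended.

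Otherwise we apply Lemma~\ref{lem:cross} and (R3). For $j\ge2$, the route reaches level at most $f^*$ by the end of the trial. For $j=1$, it does so at most $10Im_0=10L^{12}\tau\le T^+/2$ steps later, since every step gains at least $1$. Finally, $f(y_i)\le f(u)$ and
\[
\frac{\gamma\, r^+(y_i)}{2^{11}L}\ \ge\ \frac{\gamma\, r^+(u)}{2^{12}L}\ \ge\ \gamma^+r^+(u).
\]
So the leg has ended once the level is at most $f^*$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:likely}}

There are at most $nL^5$ regions. By (R2), the number of relays of a region is binomial with mean at most $pKm=\ell$. It exceeds $2\ell$ with probability at most $e^{-\ell/3}$. If the region has at least $m$ gates, then the number of relays among its $m$ lowest gates is binomial with mean $L^2$. It is below $L^2/2$ with probability at most $e^{-L^2/8}$. If no region has either of these deviations, then (E1) holds.

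Condition on all marks, and assume that there is no such deviation. The marks determine which nodes have $W$-ties. The ends of these ties are independent and uniform among the relays of $W$. The route visits each node other than $t$ at most once, so the $W$-ties that it meets form an independent sequence. If $W$ has at least $m$ gates, each of these ties ends at one of the $m$ lowest with probability at least $(L^2/2)/(2\ell)=1/(4K)$. So (E2) fails for $W$ with probability at most $n(1-1/(4K))^{\ell}\le ne^{-L^2/4}$.

By (F1), the number of surprises in $T^+$ steps is dominated by a binomial variable of mean at most $2L^{12}$. So (E3) fails with probability at most $2^{-L^{13}}$.

For (E4), condition on the past at the start of a trial. By (F1), the expected number of surprises in the trial is at most $4/L\le1/2$. A degenerate trial therefore succeeds with probability at least $1/2$.

In a nondegenerate trial, candidate $i$ is present with probability $q$. Given this, the other unrevealed marks are still independent, so with probability at least $1/2$ none of them becomes a surprise during the trial. In that case the route follows the old route until it enters $Q_i$, and candidate $i$ is the only surprise. These events are disjoint for different $i$. The trial thus succeeds with probability at least
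\[
\frac{\tau}{2I}\cdot\frac q2=\frac1{4L^{10}} .
\]
Hence (E4) fails with probability at most $e^{-L^2/4}$. The sum of all these failure probabilities is $o(n^{-2})$. \qed

\subsection{Proof of Lemma~\ref{lem:drift}}

We use induction on time. Let $s\le T^+$, and suppose that the leg has not ended by time $s-1$ and that $x_0,\dots,x_{s-1}\in B(u,\eps^+r^+(u))$. Within distance $2I$ of these nodes we have $r\le r^+\le2r^+(u)$. Put $D=2\eps r^+(u)$, so that $D\ge4I$.

Call a region \emph{active} if one of its present marks touches one of $x_0,\dots,x_{s-1}$. By (F2) and (E3), there are at most $N=L^{13}$ active regions. By (R2), an active region has diameter at most $D$. The set of all nodes touched by its marks therefore has diameter at most $D+4I\le2D$.

It follows that each of the first $s$ steps covers a distance of at most $2D$. A new tie joins two nodes touched by marks of one active region. Any other jump is the first step of an old leg, to which (N2) applies.

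Now cut the path $x_0,\dots,x_s$ as follows. Follow it to its first touched node, and let $W$ be a region with a present mark touching this node. Skip to the last of $x_0,\dots,x_{s-1}$ that is touched by a present mark of $W$. Take one step, and repeat. Always treat the final step, from $x_{s-1}$ to $x_s$, as a single step.

No region is used twice. So the path consists of at most $N$ skips, at most $N+1$ single steps, and at most $N+1$ pieces of old routes. Each skip and each single step covers a distance of at most $2D$. By~\eqref{eq:straight}, and by (N2) for its last unfinished leg, a piece covers a distance of at most $\Lambda$ times its gain plus $D$. The pieces gain less than $\gamma^+r^+(u)$ in total. Since $\Lambda\gamma^+\le\eps$, we obtain
\[
d(u,x_s)\le\Lambda\gamma^+r^+(u)+5(N+1)D\le11(N+1)\,\eps\, r^+(u)\le\beta\eps\, r^+(u)=\eps^+r^+(u). \qed
\]

\subsection{Proof of Lemma~\ref{lem:cross}}

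Write $y,Q,W$ for $y_i,Q_i,W_i$. The trial starts at a calm time, and its only surprise is $(Q,W)$. By induction on time, all its scans are for $W$. Every present mark that touches one of its nodes is then $(Q,W)$ or a relay mark of $W$ found during the trial.

The surprise occurs within the first $\tau$ steps. By (E1), at most $2\ell$ further marks are found. Each of them is found at a touched node, and by (F3) each mark stops touching the route less than $4I$ steps after it is found. Let $v$ be the node that follows the last touched node of the trial. It is reached at most $4I(2\ell+1)\le\tau/4$ steps after the surprise, and from $v$ the trial follows the old route.

A jump from a touched node would land on a relay, which is itself touched. So the step into $v$ is local, and $d(v,W)\le I+\ell+1\le3I$. It remains to show that $f(v)\le\theta$.

First we show that $f(v)\le f(y)$. The route first enters $Q$ during the run of local steps that leads to $y$, at level at most $f(y)+b$. If it completes this run, then it visits the touched node $y$. If not, it leaves the run by a jump to a relay. It then makes $I\ge b$ local steps through touched nodes, since the core of a relay has no ties. In both cases $f(v)\le f(y)$.

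Now suppose that $W$ has at least $m$ gates. By (E1) it has a relay. We claim that between the surprise and $v$ the route visits at least $\ell$ nodes with $W$-ties. There are two cases.
\begin{enumerate}
\item The route visits no core of a relay in this period. Then it never jumps from a touched node. So it passes through $y$ and goes on by local steps through $B(y,\ell)\subseteq Q$. This gives $\ell$ nodes with $W$-ties.
\item The route visits such a core. After its last visit to one, it never jumps from a touched node. Its next $\ell$ nodes therefore lie in the zone of that relay and outside all cores of relays. They all have $W$-ties.
\end{enumerate}
By (E2), one of these ties ends at one of the $m$ lowest gates of $W$. After the step from the node that holds this tie, the level of the route is at most the level of that gate. Hence $f(v)\le\theta$. \qed

\section{Related Work}\label{sec:related}

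\paragraph{Navigability of special graphs.}
Polylogarithmic greedy diameter is achievable for graphs of bounded growth~\cite{DHLS}, bounded doubling dimension~\cite{Slivkins} or bounded treewidth~\cite{Fraigniaud}, and for graphs that exclude a fixed minor~\cite{AG}. The lower bound of~\cite{FLL} shows that some restriction on the graph is needed for this. Theorem~\ref{thm:main} makes no restriction and has a weaker conclusion.

\paragraph{Hierarchies of volumes.}
Sorting the parts of a graph by the volumes of their balls, and treating dense and sparse parts at different stages, is a standard technique for distance oracles and emulators~\cite{TZ1,TZ2}. Arguments based on the growth of balls also underlie the routing bounds of~\cite{FGKLL,FG}, which are the closest results to ours. Our radii $r_j$ follow this tradition. In emulators and in~\cite{FG}, however, a path may ignore an unhelpful edge. The bridges and the choice of regions in Lemma~\ref{lem:regions} are what allow us to do without this freedom.

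\paragraph{Complex contagions.}
Centola and Macy~\cite{CM} argued that behaviors which need several confirmations travel only over wide bridges. Ghasemiesfeh, Ebrahimi and Gao~\cite{GEG} analyzed such contagions rigorously in small world models. The later paper~\cite{EGGS} identified the exponents at which Kleinberg's random ties form wide bridges at all scales, by a recursion in which each bridge plants a new seed. We use none of its theorems, but its wide bridges resemble ours. There, several ties are needed because a node requires several infected neighbors. Here, they are needed because the greedy rule requires several options before its choice is a good one.

\appendix

\section{Proofs of Lemma~\ref{lem:cover} and Lemma~\ref{lem:par}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
We follow the ball-growing argument of~\cite{AP}, which works in phases. At the start of a phase, let $A$ be the set of nodes whose $\rho$-balls are not yet contained in a chosen set. While $A$ is nonempty, pick $u\in A$ and put $A_i=A\cap B(u,2\rho i)$. Take the least $i\ge0$ with $|A_{i+1}|\le2|A_i|$. Choose the set $\bigcup_{w\in A_i}B(w,\rho)$, and delete $A_{i+1}$ from $A$.

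If $i\ge1$, then $2^i<|A_i|\le n$. So $i\le L-1$, and the chosen set has diameter at most $4L\rho$. The nodes left in $A$ are more than $2\rho$ away from $A_i$, so the sets chosen in one phase are disjoint. Each phase covers the balls of at least half of the nodes with which it began. Hence there are at most $L+1\le2L$ phases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:par}]
We have $\log K=O(L^{2/3}(\log L)^{1/3})$, so $K=n^{o(1)}$. Also $K\ge\beta^k$ and $K^k=L^{30k^3}\ge2^{L}\ge n$. The $\tau_j$ increase with $j$, so $\tau_j\ge K^3$.

(a) We have $T_1\le\beta K^3$. For $j\ge2$ we have $T_j=4L^{14}\beta^{j+k+1}T_{j-1}\le\beta^{2k+2}T_{j-1}$. Thus $T_j\le\beta^{2k^2}K^3=K^4$. Next, $m_k>K^k\ge n$. Finally, $R$ and $1/\gamma_k$ are $n^{o(1)}$.

(b) The right side equals $L^8\tau_j/K$. This is $m_0$ when $j=1$. By (a), it is at most $L^8K^3=m_1$ for every $j$.

(c) We have $\gamma_jR=\beta^{-j}Im_0$. This is at least $I$ because $m_0\ge\beta^k$, and at most $L^{12}K^3/\beta\le\tau_j$. Also $\eps_{j-1}R\ge\eps_0R=\beta Im_0$.

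(d) We have $4I(2\ell+1)\le12L^6K^2\le K^3/4$, and $Im_0=L^4K\cdot L^8K^2=L^{12}\tau_1$.
\end{proof}

\end{document}
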